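\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\half}{\mathbb{H}^-}
\newcommand{\s}{{\underline s}}
\newcommand{\rr}{{\underline r}}
\newcommand{\sm}{\setminus}
\newcommand{\ovl}{\overline}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\osc}{osc}

\title{Uniform Bounds for Components in Exponential Parameter Space\\[1ex]
\large Bornes uniformes pour les composantes de l'espace des param\`etres exponentiel}
\author{Claude}
\date{Autonomous unpublished manuscript}

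\begin{document}
\maketitle

\begin{abstract}
We consider the exponential maps $E_\kappa\colon z\mapsto e^z+\kappa$. For every hyperbolic component $W$, we determine the inverse of the conformal isomorphism $\Phi_W\colon W\to\half$ up to an absolute additive constant. This is an explicit and uniform version of Schleicher's theorem on the boundary of $W$. We prove that a parameter ray lands at every point of $\partial W$, and that non-hyperbolic components have uniformly bounded diameters; their boundedness was conjectured by Rempe and Schleicher. We also prove Rempe's conjecture that a periodic dynamic ray lands at every repelling periodic point, unless the singular value escapes.

\medskip\noindent{\bf R\'esum\'e.}
Nous calculons $\Phi_W^{-1}$ \`a une constante absolue pr\`es pour toute composante hyperbolique $W$ de la famille exponentielle. Un rayon param\'etrique aboutit en tout point de $\partial W$, et les composantes non hyperboliques sont de diam\`etre uniform\'ement born\'e. Si la valeur singuli\`ere ne s'\'echappe pas, un rayon p\'eriodique aboutit en tout point p\'eriodique r\'epulsif.
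\end{abstract}

\section*{Version fran\c{c}aise abr\'eg\'ee}

Notons $a_n(\kappa)$ le $n$-i\`eme point de l'orbite singuli\`ere. Sur un ensemble connexe sans param\`etre attractif ni parabolique, ainsi que sur une composante hyperbolique de p\'eriode $>n$, l'oscillation de $\Im a_n$ est au plus $C_1n^2$. En effet, lorsque $a_n$ s'\'eloigne verticalement des points pr\'ec\'edents, l'application de retour ressemble \`a une exponentielle, et le param\`etre doit traverser des barri\`eres form\'ees de param\`etres attractifs et paraboliques. La position des composantes hyperboliques et la borne pour les composantes non hyperboliques en d\'ecoulent. Si aucun rayon p\'eriodique n'aboutit en un point p\'eriodique r\'epulsif, la m\^eme estimation montre que l'orbite singuli\`ere s'\'echappe ou cro\^{\i}t lentement. Un argument d'aire exclut le second cas.

\section{Introduction}

This note concerns the parameter plane of the maps $E_\kappa(z)=e^z+\kappa$, whose study goes back to Baker and Rippon \cite{BR}, Eremenko and Lyubich \cite{EL1,EL2}, and Devaney, Goldberg and Hubbard \cite{DGH}. We denote the singular orbit by
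\[
a_n=a_n(\kappa):=E_\kappa^{\circ(n-1)}(\kappa)\qquad(n\ge1).
\]
A parameter is {\em attracting}, {\em parabolic} or {\em indifferent} if $E_\kappa$ has a cycle of that type, and {\em escaping} if $a_n\to\infty$. {\em Hyperbolic components} are the components of the set of attracting parameters, and {\em non-hyperbolic components} are the components of the interior of its complement.

Let $W$ be a hyperbolic component of period $n$, and let $\Phi_W(\kappa)$ be the sum of the points of the attracting cycle. Then $\exp\Phi_W$ is the multiplier, and $\Phi_W$ maps $W$ conformally onto the left half plane $\half$ \cite{BR,EL2}. Schleicher \cite{S2} proved that $\Phi_W$ extends to a homeomorphism of the closures in $\C$. A detailed proof is due to Rempe and Schleicher \cite{RS1}. The essential point is that $\Phi_W^{-1}(\zeta)$ cannot tend to $\infty$ while $\zeta$ converges. This is shown by contradiction, which does not tell where $\Phi_W^{-1}(\zeta)$ is. Lower bounds for $|\kappa|$ in terms of combinatorics are given in \cite{R2,RS1}.

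For $n\ge2$ and $\kappa\in W$, the Fatou component of $a_n$ contains a left half plane. Take a curve in this component which starts at $a_n$ and ends with a horizontal ray to $-\infty$. For $j<n$, its pull-back starting at $a_j$ tends to $+\infty$, with imaginary part converging to a number $2\pi s_j$. The {\em address} $s_1\dots s_{n-1}$ depends only on $W$, and $s_1,\dots,s_{n-2}\in\Z$, $s_{n-1}\in\Z+\frac12$ \cite{S1}. Put $F(t)=e^t-1$ for $t\ge0$. Our main result is the following.

\begin{theorem}\label{ThmHyp}
There is an absolute constant $C$ such that for every hyperbolic component $W$ of period $n\ge2$ with address $s_1\dots s_{n-1}$, and every $\zeta\in\half$,
\[
\bigl|\Phi_W^{-1}(\zeta)-T_W(\zeta)-2\pi is_1\bigr|\le C,
\]
where
\[
T_W(\zeta):=\max\Bigl\{F^{\circ(1-n)}\bigl(|\zeta-2\pi ins_1|\bigr),\
\max_{1\le j<n}F^{\circ(1-j)}\bigl(2\pi|s_j-s_1|\bigr)\Bigr\}.
\]
\end{theorem}

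(For period one, $\Phi_W^{-1}(\zeta)=\zeta-e^\zeta$.) In particular, $\Phi_W^{-1}$ is bounded on bounded sets. By the local arguments of \cite[Section 2]{RS1}, this gives Schleicher's theorem, and the estimate then extends to $\partial\half$. It shows, for instance, that the boundary arcs of all sectors of all hyperbolic components have uniformly bounded diameters.

We next consider how $\partial W$ is approached from outside. Let $\s\in\Z^\N$ be bounded, and let $\sigma$ be the shift. The {\em dynamic ray} $g_\s=g_\s^\kappa$ is a curve of escaping points with $E_\kappa(g_\s(t))=g_{\sigma\s}(F(t))$ and $g_\s(t)=t+2\pi is_1+o(1)$ as $t\to\infty$. It is obtained by pulling back tails of rays, and it is defined for all $t>0$ unless $\kappa\in g_{\sigma^k\s}$ for some $k\ge1$. Different rays are disjoint \cite{SZ1}. For each $t>0$, the equation $g_\s^\kappa(t)=\kappa$ has a unique solution $\kappa=G_\s(t)$. The {\em parameter rays} $G_\s$ are disjoint curves of escaping parameters, and
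\begin{equation}\label{EqRay}
a_n(G_\s(t))=F^{\circ(n-1)}(t)+2\pi is_n+o(1)\qquad\text{as $n\to\infty$ or $t\to\infty$}
\end{equation}
\cite{FS}. A ray {\em lands} if it has a limit in $\C$ as $t\searrow0$. Every periodic parameter ray lands at a parabolic parameter, and every parabolic parameter is such a landing point (\cite[Theorem 1.3]{S2}; see also \cite[Proposition 3]{R1}). We extend the second statement to the whole boundary.

\begin{theorem}\label{ThmPara}
Every boundary point of every hyperbolic component is the landing point of a parameter ray with bounded address.
\end{theorem}

The Squeezing Lemma of \cite{RS1} (see also \cite{RS2}) shows that a non-hyperbolic component contains no curve to $\infty$. Both \cite{S2} and \cite{RS1} suggest that such a component should be bounded. This holds uniformly.

\begin{theorem}\label{ThmQueer}
There is an absolute constant $C$ with the following property. Let $A\subset\C$ be connected and contain no attracting and at most one parabolic parameter, and let $\kappa,\kappa'\in\ovl A$. Then $|\Im(\kappa-\kappa')|\le C$. If $\Re\kappa'\ge\Re\kappa+C$, then $\Re a_{n+1}(\kappa')\ge F^{\circ n}(\Re\kappa'-1)$ for all $n\ge0$. In particular, every non-hyperbolic component has diameter at most $2C$.
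\end{theorem}

The proof of Theorem~\ref{ThmPara} passes through the following analog of Douady's landing theorem for polynomials.

\begin{theorem}\label{ThmDyn}
If $\kappa$ is not escaping, then every repelling periodic point of $E_\kappa$ is the landing point of a periodic dynamic ray.
\end{theorem}

Rempe \cite{R1} proved this up to one exceptional cycle and conjectured that there is no exception. He noted that the conjecture would imply Theorem~\ref{ThmPara}, and that it is equivalent to the absence of ``ghost limbs'': the wake of $W$ consists of $\ovl W$, the subwakes and parameter rays. The conjecture was proved for bounded singular orbits by Benini and Lyubich \cite{BL}. See also \cite{SZ2,BF}, and the appendix of \cite{BeR}, where the general case is stated as open.

All four theorems rest on a bound for the oscillation of $\Im a_n$ on connected sets of parameters (Theorem~\ref{ThmOsc}). We use the following standard facts; see \cite{EL2} and \cite[Section 2]{RS1}.
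\begin{itemize}
\item Periodic Fatou components are attracting or parabolic basins or Siegel disks. Attracting and parabolic cycles attract the singular orbit. If the singular orbit escapes or is preperiodic (a {\em Misiurewicz parameter}), then all cycles are repelling.
\item The {\em bifurcation locus}, that is, the complement of all hyperbolic and non-hyperbolic components, is nowhere dense. It contains all escaping and indifferent parameters, and Misiurewicz parameters are dense in it. Every $\kappa\in\partial W$ is indifferent. There are countably many parabolic parameters. The half plane $\Re\kappa<-1$ lies in the component of period one.
\item As functions of $\kappa$, periodic points have only algebraic singularities \cite[Theorem 2]{EL2}. Hence they can be continued along every path which avoids parabolic parameters.
\end{itemize}

\section{Barriers in Parameter Space}

We write $E=E_\kappa$, $\D_r(z)$ for an open disk, and $\osc=\sup-\inf$; for arguments this refers to a continuous branch. On a simply connected domain avoiding $a_1,\dots,a_k$, all branches of $E^{\circ(-k)}$ exist and are univalent. We first show that they create little winding. (Winding numbers of pulled back curves also play a role in \cite{FS}.)

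\begin{lemma}\label{LemWind}
Let $\psi$ be a branch of $E^{\circ(-k)}$ on a domain which contains a point $b$ and a simple compact arc $\gamma\not\ni b$. Then
\[
\osc_\gamma\arg(\psi(z)-\psi(b))\le\osc_\gamma\arg(z-b)+2\pi k .
\]
\end{lemma}

\begin{proof}
It suffices to treat one step: if $E(b)\notin E(\gamma)$, then $\omega:=\osc_\gamma\arg(z-b)$ is at most $\osc_\gamma\arg(E(z)-E(b))+2\pi$. Assume $\omega>2\pi$. In the coordinate $\zeta=\log(z-b)$ we have $E(z)-E(b)=e^bh(\zeta)$, where $h(\zeta)=\exp(e^\zeta)-1$. The lift of $\gamma$ contains a crosscut $\gamma'$ joining the two sides of a strip $\pi l<\Im\zeta<\pi l'$, with integers $l<l'$ and $\pi(l'-l)\ge\omega-2\pi$.

Apply the argument principle to $h$ on the part of the strip between $\gamma'$ and a vertical segment far to the left. On the horizontal sides, $h$ is real and non-zero. On the vertical segment $h\sim e^\zeta$, so $\arg h$ increases there by $\pi(l'-l)$ from bottom to top. As $h$ has no poles, $\arg h$ increases by at least this amount along $\gamma'$.
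\end{proof}

For $t>0$, the map $u\mapsto-te^u$ has an attracting fixed point if $t<e$, the parabolic fixed point $-1$ if $t=e$, and an attracting cycle of period two if $t>e$ (compare \cite{BR}). The next lemma says that this line of parameters survives a perturbation. Put $\Sigma=\{u\colon|\Im u|<H\}$.

\begin{lemma}\label{LemModel}
For some absolute constant $H>1$, one can assign to every univalent $\phi\colon\Sigma\to\C$ with $\phi(0)=0$ and $\phi'(0)=1$ a continuous function $y_\phi\colon[0,\infty)\to(-1,1)$, vanishing outside $[2,3]$ and depending continuously on $\phi$, with the following property. Let $t>0$ and $v=-t+iy_\phi(t)$. Let $f$ be an entire function such that
\begin{equation}\label{EqReturn}
f(u)=\phi^{-1}(\phi(v)e^u)\qquad\text{whenever }\phi(v)e^u\in\phi(\Sigma).
\end{equation}
Then the ray $v+(-\infty,0]$ lies in the Fatou set of $f$.
\end{lemma}

\begin{proof}
As $H\to\infty$, both $\phi$ and $\phi^{-1}$ converge to the identity on compact sets, uniformly in the choice of $\phi$. For $v$ near $-e$, the map \eqref{EqReturn} therefore has a fixed point near $-1$, whose multiplier $\mu$ is holomorphic in $v$. If $\phi$ is the identity, then $v=\mu e^{-\mu}$, so $d\mu/dv\ne0$ and $\mu$ is real for real $v$. Hence for $t$ in a fixed small interval around $e$ and for large $H$, there is a unique small real $y$ such that $\mu$ is real at $v=-t+iy$. Let $y_\phi(t)$ be this $y$, multiplied by a fixed cut-off function which is supported in that interval and equals $1$ near $e$. Then $y_\phi\to0$ uniformly as $H\to\infty$.

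Suppose that the conclusion fails for a sequence of data with $H\to\infty$ and $t\to t_*\in[0,\infty]$.

{\bf(1)} Let $t_*=\infty$, so that $v=-t$. By Koebe's theorem, $|\phi''/\phi'|\le\eps:=4/H$ on the real axis. Hence $|\phi(v)|\le te^{\eps t}$, and $\phi(\D_1(v))$ contains the disk of radius $e^{-\eps t}/4$ around $\phi(v)$. Put $r=e^{-t/2}$. If $|u|<r$, then $|\phi(v)(e^u-1)|\le2rte^{\eps t}<e^{-\eps t}/4$, so $f(u)\in\D_1(v)$. If $\Re u<1-t$, then $|\phi(v)e^u|\le te^{\eps t-t+1}<r/4$, so $f(u)\in\D_r(0)$. Thus $f^{\circ2}$ maps the half plane $\Re u<1-t$ into itself. This half plane lies in the Fatou set and contains the ray.

In the remaining cases, $f\to f_*(u):=-t_*e^u$ uniformly on left half planes. The image of the ray eventually lies in any given neighborhood of $I=[f_*^{\circ2}(0),0]$. Since $f_*^{\circ2}$ is non-decreasing, $f_*^{\circ2k}(I)=[f_*^{\circ(2k+2)}(0),f_*^{\circ2k}(0)]$.

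{\bf(2)} If $t_*\ne e$ is finite, then these intervals converge to an attracting fixed point of $f_*^{\circ2}$. So a neighborhood of $I$ lies in an attracting basin of $f$ for all maps far enough in the sequence.

{\bf(3)} If $t_*=e$, then the intervals converge to $-1$ from the right. The map $f$ has a fixed point $u_f\to-1$ with {\em real} multiplier $\mu\to-1$. Choose $\beta$ so that $f$ has no quadratic term in the coordinate $x=(u-u_f)/(1+\beta(u-u_f))$; then $\beta\to-\frac14$. Since $f_*$ has Schwarzian derivative $-\frac12$, the map $f$ becomes $x\mapsto\mu x\bigl(1-(\frac1{12}+o(1))x^2+O(x^3)\bigr)$, with uniform error terms. In the coordinate $w=x^{-2}$, the second iterate is
\[
w\mapsto\mu^{-4}\bigl(w+\tfrac13+o(1)+O(|w|^{-1/2})\bigr).
\]
Fix a large $P$. As soon as $\mu^{-4}(P+\frac14)\ge P$, the petal $\{\Re x>0,\ \Re x^{-2}>P\}$ is invariant under $f^{\circ2}$, and so lies in the Fatou set. Some $f_*^{\circ2k}(I)$ is a compact subset of the limiting petal. Hence a neighborhood of $I$ eventually lies in the Fatou set of $f$.

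Each case gives a contradiction.
\end{proof}

Fix this $H$. For $n\ge1$, let
\[
V_n:=\{\kappa\colon|\Im(a_n-a_j)|\ge H\text{ for all }j<n\}.
\]
For $\kappa\in V_n$, there is a univalent map $\psi\colon\Sigma\to\C$ with $E^{\circ(n-1)}(\psi(u))=a_n+u$ and $\psi(0)=\kappa$. Put $\phi=(\psi-\kappa)/\psi'(0)$ and $\Gamma_\kappa(t)=\psi(-t+iy_\phi(t))$ for $t>0$. The {\em barrier of level $n$} is
\[
B_n:=\{\kappa\in V_n\colon a_{n+1}\in\Gamma_\kappa\}.
\]

\begin{proposition}\label{PropBarrier}
(a) Every $\kappa\in B_n$ is attracting or parabolic. If it is attracting, then its period divides $2n$. If the period equals $2n$ and the address is $s_1\dots s_{2n-1}$, then $|\Im a_n-2\pi s_n|\le2\pi n$.

(b) The set $B_n$ is closed, and there is a locally constant function $m$ on $V_n\sm B_n$ with $|\Im a_n-m|\le2\pi(n+1)$.
\end{proposition}

\begin{proof}
Lemma~\ref{LemWind}, applied to straight segments, gives
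\begin{equation}\label{EqWind}
\osc\arg(\psi-\kappa)\le2\pi n\qquad\text{on }\{u\in\Sigma\colon\Re u<0\}.
\end{equation}

(a) Write $a_{n+1}=\psi(v)$ with $v=-t+iy_\phi(t)$, so that $a_{2n}=a_n+v$. We have $E(a_n+u)-\kappa=\psi'(0)\phi(v)e^u$. Therefore $f(u)=E^{\circ n}(a_n+u)-a_n$ satisfies \eqref{EqReturn}, and the ray $a_{2n}+(-\infty,0]$ lies in a Fatou component $U$ of $E$.

It follows that $\kappa$ is in the Fatou set, and so is a left half plane, which must belong to $U$. Thus $E(U)$ lies in the Fatou component of $\kappa$, and $E^{\circ2n}(U)\subset U$. As $E$ is not injective on $U$, this component is an attracting or parabolic basin whose period divides $2n$.

In the attracting case of period $2n$, the above ray can be used to compute the address. Its pull-back starting at $a_n$ is a branch of $\log(\psi-\kappa)$ on $v+(-\infty,0]$. So the last claim follows from \eqref{EqWind}.

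(b) The germ of $\psi$ at $0$ depends continuously on $\kappa\in V_n$. By compactness of the normalized univalent maps, so do $\phi$, $\psi$ and $\Gamma_\kappa$. The preimage of $\Gamma_\kappa$ under $E$ consists of the disjoint simple curves $L(t)=\log(\Gamma_\kappa(t)-\kappa)$, which are translates of each other by $2\pi i\Z$. As $t\to0$, we have $\Re L\to-\infty$. As $t\to\infty$, we have $\Re L\to+\infty$ and $\Im L$ converges to a multiple of $\pi$, because $L$ arises from the ray $a_n-t$ by $n$ successive logarithms. These limits are locally uniform in $\kappa$.

Now $\kappa\in B_n$ if and only if $a_n$ lies on one of these curves, so $B_n$ is closed. On $V_n\sm B_n$, let $m(\kappa)$ be the limit of $\Im L$ for the curve immediately below $a_n$; this is locally constant. By \eqref{EqWind}, the imaginary part of each curve stays within $2\pi n$ of its limit, and the inequality follows.
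\end{proof}

\begin{theorem}\label{ThmOsc}
There is an absolute constant $C_1$ such that $\osc_A\Im a_n\le C_1n^2$ in both of the following cases.

(a) $A$ is connected and meets each of $B_1,\dots,B_n$ in at most one point. (This holds for all $n$ if $A$ is connected and contains no attracting and at most one parabolic parameter.)

(b) $A$ is a hyperbolic component of period greater than $n$.
\end{theorem}

\begin{proof}
For each $j\le n$ there is a real $y_j$ with $|\Im a_j-y_j|\le2\pi j$ on $A\cap B_j$. This is trivial in case (a). In case (b), $A$ can meet $B_j$ only if its period is $2j$, and then we take $y_j=2\pi s_j$.

Let $I_j$ be the interval $\Im a_j(A)$. Put $X_j=\{y_1,\dots,y_n\}\cup I_1\cup\dots\cup I_j$ and $r=2\pi(n+2)$. We claim that every component of $I_j\sm X_{j-1}$ has length at most $2H+4r$. Otherwise $I_j\sm X_{j-1}$ contains an interval $[y-H-2r,y+H+2r]$. Then $A':=\{\kappa\in A\colon|\Im a_j-y|\le r\}$ is contained in $V_j\sm B_j$. With $m$ from Proposition~\ref{PropBarrier} at level $j$, the sets
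\begin{align*}
&\{\kappa\in A\colon\Im a_j\ge y+r\}\cup\{\kappa\in A'\colon m\ge y\},\\
&\{\kappa\in A\colon\Im a_j\le y-r\}\cup\{\kappa\in A'\colon m<y\}
\end{align*}
are non-empty, disjoint and closed in $A$, and they cover $A$. This contradicts connectedness.

Let $c_j$ be the number of components of $X_j$, and suppose that $I_j$ meets $k_j$ components of $X_{j-1}$. Then $c_j\le c_{j-1}+1-k_j$, and $I_j\sm X_{j-1}$ has at most $k_j+1$ components. Since $\sum_{j\le n}(k_j+1)\le c_0+2n\le3n$, the total length of $X_n\supset I_n$ is at most $3n(2H+4r)$.
\end{proof}

\section{Squeezing of Components}

We now pass from imaginary parts to real parts. Write $x_j=\Re a_j$. An easy induction gives
\begin{equation}\label{EqUpper}
|E^{\circ k}(z)|\le F^{\circ k}(|\kappa|+3)-1\qquad\text{if }|z|\le|\kappa|+1 .
\end{equation}
In the other direction, an orbit which is far to the right and has small imaginary parts must either move further right or close up to an attracting cycle. Arguments of this type go back to \cite{BR}; see also \cite{S1,RS1}.

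\begin{lemma}\label{LemStep}
Suppose that $x:=x_j=\max_{i\le j}x_i\ge0$, that there is no attracting cycle of period dividing $j+1$, and that
\begin{equation}\label{EqStep}
|\kappa|+|\Im a_{j+1}|+j(x+1)+2\le e^x/2 .
\end{equation}
Then $x_{j+1}\ge e^x/2$.
\end{lemma}

\begin{proof}
Since $|a_{j+1}-\kappa|=e^x$, we have $|x_{j+1}|\ge e^x/2+j(x+1)+2$. Suppose that $x_{j+1}\le-j(x+1)-2$, and put $r=e^{-j(x+1)}$. As $|E'|\le e^{x+1}$ on $\D_1(a_i)$ for $i\le j$, the map $E^{\circ j}$ sends $\D_r(\kappa)$ into $\D_1(a_{j+1})$. The half plane $\Re z<x_{j+1}+1$ is mapped by $E$ into $\D_{r/e}(\kappa)$. So $E^{\circ(j+1)}$ has an attracting fixed point, a contradiction.
\end{proof}

\begin{lemma}\label{LemFast}
For all $M,K>0$ there are constants $c(M)\ge30$ and $c(M,K)\ge2$ with the following properties.

(a) Let $T\ge0$ and $1\le N\le\infty$. Suppose that there is no attracting cycle of period at most $N$, that $|\Im a_j|\le F^{\circ(j-1)}(T)+Mj^2$ for $j\le N$, and that $x_1\ge T+c(M)$. Then $x_{j+1}\ge e^{x_j}/2$ for $j<N$. For $j\le N$,
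\[
x_j\ge F^{\circ(j-1)}(x_1-1)+1,\qquad x_j\ge j,\qquad x_j\ge F^{\circ(j-1)}(T)+c(M).
\]

(b) Suppose that $\kappa$ is not attracting, $|\kappa|\le K$, and $|\Im a_j|\le Mj^2$ for all $j$. If $x_n>c(M,K)+3\log n$ for some $n$, then $x_{n+k}\ge F^{\circ k}(x_n-1)$ for all $k\ge0$.
\end{lemma}

\begin{proof}
Note that $x_{j+1}\ge e^{x_j}/2$ implies $x_{j+1}-1\ge F(x_j-1)$.

(a) Use induction on $j$, and write $c=c(M)$. The first displayed inequality implies the other two, because $F'\ge1$ and $F(u)\ge u+1$ for $u\ge2$. With $x=x_j\ge c$, the left side of \eqref{EqStep} is then at most $(2x+M)+e^{x-c}+M(x+1)^2+x(x+1)+2$. This is less than $e^x/2$ if $c$ is large, so Lemma~\ref{LemStep} applies.

(b) Write $c=c(M,K)$, and consider the first $j$ with $x_j>c+3\log j$. Then $x=x_j=\max_{i\le j}x_i$ and $j\le e^{x/3}$, so \eqref{EqStep} holds if $c$ is large. Hence $x_{j+1}\ge e^{x_j}/2\ge x_j+3$, and the same argument applies to $j+1$ and to all later indices.
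\end{proof}

Translating $\kappa$ by $2\pi ik$ translates the whole dynamical plane by $2\pi ik$. It adds $k$ to all $s_j$, and $2\pi ink$ to $\Phi_W$.

\begin{proof}[Proof of Theorem~\ref{ThmQueer}]
By Theorem~\ref{ThmOsc} and continuity, $|\Im(a_j(\kappa')-a_j(\kappa))|\le C_1j^2$ for all $j$. The case $j=1$ is the first claim. No parameter in $\ovl A$ is attracting, so $\Re\kappa\ge-1$. After a translation, $|\Im\kappa|\le\pi$, and then $T:=|\kappa|+3\le\Re\kappa+9$. By \eqref{EqUpper}, $|\Im a_j(\kappa')|\le F^{\circ(j-1)}(T)+C_1j^2$. If $\Re\kappa'\ge\Re\kappa+9+c(C_1)$, then Lemma~\ref{LemFast}(a) with $N=\infty$ gives the second claim. A non-hyperbolic component contains no attracting, parabolic or escaping parameter, so the last claim follows.
\end{proof}

A branch $\psi$ of $E^{\circ(-k)}$ on $\D_r(z)$, with $k\ge1$, omits the value $\psi(z)+2\pi i$. As in \cite{EL2}, Koebe's one quarter theorem gives
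\begin{equation}\label{EqKoebe}
|\psi'(z)|\le8\pi/r .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{ThmHyp}]
After a translation, $s_1=0$, or $n=2$ and $s_1=\frac12$. Up to a bounded error, $T_W(\zeta)$ is then equal to
\[
T(\zeta):=\max\Bigl\{F^{\circ(1-n)}(|\zeta|),\ \max_{j<n}F^{\circ(1-j)}(2\pi|s_j|)\Bigr\}.
\]
Throughout, $\kappa=\Phi_W^{-1}(\zeta)$ and $M=C_1+\pi$. Note that $\Re\kappa\ge-1$.

{\bf(1)} {\em Two estimates for $\zeta$.} Some point of the attracting cycle has negative real part, and its image lies in $\D_1(\kappa)$. By \eqref{EqUpper},
\begin{equation}\label{EqZetaUp}
|\zeta|\le\sum_{k<n}F^{\circ k}(|\kappa|+3)\le F^{\circ(n-1)}(|\kappa|+4).
\end{equation}
Now suppose that Lemma~\ref{LemFast}(a) applies to $\kappa$ with $N=n-1$ and some $T$. Put $x=x_{n-1}$. Then $n\le x+1$, $a_j=O(x^2)$ for $j<n$, and $|a_n|=e^x+O(x)$, with absolute constants. Every point of the attracting cycle is within $8\pi$ of one of $a_1,\dots,a_n$. Otherwise \eqref{EqKoebe}, applied to the branch of $E^{\circ(-n)}$ which fixes this point, would show that the cycle is not attracting. A point with negative real part can only be this close to $a_n$. Summing over the cycle, we obtain
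\begin{equation}\label{EqZeta}
\zeta=\ell a_n+O(x^3)\qquad\text{for some integer }\ell\ge1 .
\end{equation}

{\bf(2)} {\em Imaginary parts.} We claim that
\begin{equation}\label{EqIm}
|\Im a_j-2\pi s_j|\le Mj^2\qquad\text{on $W$, for all }j<n .
\end{equation}
By Theorem~\ref{ThmOsc}, it suffices to find one $\kappa\in W$ with $|\Im a_j-2\pi s_j|\le\pi$ for all $j<n$. Let $\zeta\to-\infty$ along the real axis. The numbers $\Im a_j$, $j<n$, stay bounded by Theorem~\ref{ThmOsc}, so $\Re\kappa\to+\infty$ by \eqref{EqZetaUp}. Thus \eqref{EqZeta} applies, and it gives $x_n\sim-e^x$. By the proof of Lemma~\ref{LemStep}, the ray $a_n+(-\infty,0]$ lies in the Fatou set, so it can be used to compute the address.

Let $\gamma_j$ be its pull-back starting at $a_j$. The ray itself lies to the left of $\kappa$, and $|z-\kappa|\ge e^x$ on it. So $\Re z\ge x_{n-1}$ on $\gamma_{n-1}$, and $\Im z$ varies by at most $\pi$. If $\Re z\ge x_{j+1}-1$ on $\gamma_{j+1}$, then $\Re(z-\kappa)\ge e^{x_j}/2-1-x_1\ge e^{x_j-1}$ there. Hence $\Re z\ge x_j-1$ on $\gamma_j$, and again $\Im z$ varies by at most $\pi$. By downward induction, this proves \eqref{EqIm}.

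{\bf(3)} {\em Real parts.} By \eqref{EqIm}, $\Im\kappa$ is bounded, so $|\kappa|\le\Re\kappa+O(1)$. Choose an absolute constant $C_2$ with $F^{\circ(j-1)}(C_2)\ge Mj^2$ for all $j$. Since $F$ is superadditive, \eqref{EqUpper} and \eqref{EqIm} give $2\pi|s_j|\le F^{\circ(j-1)}(|\kappa|+3+C_2)$. Together with \eqref{EqZetaUp}, this shows that $T(\zeta)\le\Re\kappa+O(1)$.

Conversely, suppose that $x_1\ge T(\zeta)+c$ for a large absolute constant $c$. By \eqref{EqIm}, Lemma~\ref{LemFast}(a) applies with $T=T(\zeta)$. Then \eqref{EqZeta} gives $|\zeta|\ge e^x/2\ge F^{\circ(n-1)}(x_1-1)$. So $T(\zeta)\ge x_1-1$, a contradiction.
\end{proof}

\section{Landing of Dynamic Rays}

We first prove Theorem~\ref{ThmDyn} for slowly growing singular orbits. The use of the linearizing map and of the area of the quotient torus comes from the polynomial theory \cite{ELe,H}. Pulling back pieces of rays towards the periodic point is the method of \cite{BL,BeR}. Here the singular orbit may be unbounded, so only finitely many pull-backs are under control at any one time.

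\begin{proposition}\label{PropSlow}
Suppose that $\Re a_n\le c+3\log n$ for some $c$ and all $n$. Then every repelling periodic point of $E$ is the landing point of a periodic dynamic ray.
\end{proposition}

\begin{proof}
Consider a repelling cycle of period $p$, and let $\nu$ be a $p$-th root of its multiplier. Put $\mathcal L=\C\times\Z/p\Z$. For $w=(u,i)\in\mathcal L$, write $|w|=|u|$ and $\nu w=(\nu u,i+1)$. The Poincar\'e functions of the cycle define a locally univalent map $\Lambda\colon\mathcal L\to\C$ which sends the $p$ origins to the cycle and satisfies $E(\Lambda(w))=\Lambda(\nu w)$.

Let $R$ be a large integer; all constants below are independent of $R$. Put
\[
N=R^6,\qquad t_0=e^{3R},\qquad\Omega=\{z\colon\Re z>R\},\qquad d(z)=\Re z-R .
\]
The half plane $\Omega$ avoids the cycle and the points $a_1,\dots,a_N$. Let
\[
X=\{w\in\mathcal L\colon\log|w|\le R^5,\ \Re\Lambda(w)\ge2R\},\qquad
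\rho(w)=\frac{d(\Lambda(w))}{|w|\,|\Lambda'(w)|}.
\]
Note that $|w|\ge1$ on $X$.

{\bf(1)} {\em Lifting.} Let $w\in X$ and $z=\Lambda(w)$. Let $Q(z)$ be the union of the disks $\D_{d(z')/2}(z')$ over $z'\in[z,z+t_0]$; it is convex. We claim that $\Lambda$ has an inverse branch $\chi_w$ on $Q(z)$ with $\chi_w(z)=w$.

Let $\psi$ be the branch of $E^{\circ(-N)}$ on $\Omega$ with $\psi(z)=\Lambda(\nu^{-N}w)$. This point is within $O(e^{R^5}|\nu|^{-N})$ of a point $\alpha$ of the cycle. As $\psi$ omits $\alpha$, Koebe's theorem gives $|\psi'|/|\psi-\alpha|\le4/d$. We have $\int|dz|/d\le3R$ along $[z,z+t_0]$, and every point of $Q(z)$ is joined to $z$ by a path with $\int|dz|/d\le3R+1$. So $|\psi-\alpha|\le e^{12R+4}|\psi(z)-\alpha|$ on $Q(z)$, and the right side tends to $0$ as $R\to\infty$. We can therefore set $\chi_w=\nu^N\Lambda^{-1}\circ\psi$, using the local inverse of $\Lambda$ near $\alpha$.

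Since $\chi_w$ omits the origin, Koebe's theorem also shows that $\rho\le8$ on $X$.

{\bf(2)} {\em An annulus on which $\rho$ is small.} Suppose that $w$ and $\nu^kw$ lie in $X$, with $k\ge1$. Then $k\le N$. Writing $z=\Lambda(w)$, we obtain from \eqref{EqKoebe} that
\[
\frac{\rho(\nu^kw)}{\rho(w)}=\frac{d(E^{\circ k}(z))}{d(z)\,|(E^{\circ k})'(z)|}\le\frac{8\pi}{R}.
\]
Fix a small absolute constant $c_0>0$. For large $R$, each orbit $\{\nu^kw\}_{k\in\Z}$ has at most two points in $Y:=\{w\in X\colon\rho(w)\ge c_0R^{-3/2}\}$. In the metric $|dw|/|w|$, the set $Y$ thus has area at most $4\pi p\log|\nu|$.

Call $w$ {\em bad} if $\log|w|\le R^5/2$, $\Re\Lambda(w)\ge3R$ and $\rho(w)\ge R^{-3/2}$. For such $w$, apply Koebe's distortion theorem to $\log\chi_w$ on $\D_{d(z)/2}(z)$. It shows that $\chi_w(\D_{d(z)/4}(z))$ is a subset of $Y$ which has bounded diameter and area at least $c_0R^{-3}$. Hence the values of $\log|w|$ at bad points can be covered by $O(R^3)$ unit intervals. So there is an interval
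\[
[b-48R,b+48R]\subset[R^5/4,R^5/2]
\]
which contains none of these values.

{\bf(3)} {\em A periodic sequence of pull-backs.} The set
\[
X'=\{w\colon\log|w|\le b,\ \Re\Lambda(w)\ge3R\}
\]
is compact. It is non-empty because $\max_{|w|=r}\Re\Lambda$ grows at least linearly in $r$. Define
\[
S(w)=\nu^{-1}\chi_w(\Lambda(w)+t_0)\qquad(w\in X').
\]
We claim that $S(X')\subset X'$. First, $\Re\Lambda(S(w))=\log|\Lambda(w)+t_0-\kappa|\ge3R$. Second, along the lift of $[z,z+t_0]$, the function $\log|w|$ varies by at most $3R\sup\rho\le24R$. This settles the case $\log|w|\le b-24R$. In the other case, the lift contains no bad point, so the variation is at most $3R^{-1/2}<\log|\nu|$, and $|S(w)|<|w|$.

The map $\Lambda\circ\nu^{-1}\circ\chi_w$ is a branch of $E^{-1}$. Such branches have derivative at most $\frac12$ in modulus for $\Re z\ge2R$. Hence, in the path metric $|d\Lambda|$, the map $S$ at least halves all distances less than $1$. By compactness, there are $w\in X'$ and $q\ge1$ such that $w$ and $S^{\circ q}(w)$ have distance less than $1$. Then $S^{\circ kq}(w)$ converges as $k\to\infty$ to a fixed point $w_0$ of $S^{\circ q}$.

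{\bf(4)} {\em The ray.} For $j\in\Z/q\Z$, put $w_j=S^{\circ j}(w_0)$, $z_j=\Lambda(w_j)$ and $\chi_j=\chi_{w_j}$. Let $L_j$ be the branch of $E^{-1}$ on $\Omega$ with $L_j(z_j+t_0)=z_{j+1}$. The function $\tau_j(t)=\Re(L_j(z_j+t)-z_{j+1})$ is a homeomorphism $[t_0,\infty)\to[0,\infty)$, and $|L_j(z_j+t)-z_{j+1}-\tau_j(t)|\le\pi/2$. So the rule
\[
\gamma_{j+1}:=L_j\circ\gamma_j\circ\tau_j^{-1}
\]
defines a contraction on the complete space of $q$-tuples of curves $\gamma_j\colon[0,\infty)\to\C$ with $|\gamma_j(t)-z_j-t|\le\pi$. For its fixed point, $E$ maps $\gamma_{j+1}$ onto $\gamma_j|_{[t_0,\infty)}$. Points far out on $\gamma_0$ therefore have a periodic external address, and their real parts grow like iterates of $F$. Such points lie on the dynamic ray at this address (\cite{SZ1}, \cite[Section 3]{RS1}). So a tail of $\gamma_0$ is a tail of a periodic ray.

Let $\hat\gamma_j=\chi_j\circ\gamma_j|_{[0,t_0]}$. On the closed disk of radius $\pi$ around $z_j+t_0$ we have $\nu^{-1}\chi_j=\chi_{j+1}\circ L_j$, so $\nu^{-1}\hat\gamma_j(t_0)=\hat\gamma_{j+1}(0)$. The arcs $\nu^{-k}\hat\gamma_{-k}$, $k\ge0$, thus join to form a curve which converges to an origin of $\mathcal L$. Its image under $\Lambda$ extends $\gamma_0$ to a curve which lands on the cycle. The map $E^{\circ q}$ sends this curve onto itself and shifts the arcs by $q$ places. So the curve consists of the successive pull-backs of the tail, and it is the entire ray. Its forward images land at the other points of the cycle.
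\end{proof}

To remove the growth hypothesis, we move rays holomorphically as in \cite{R1}. For periodic $\s$, let $Z_\s$ be the closure of $\bigcup_kG_{\sigma^k\s}$. By \cite[Theorem 3]{R1}, if $g_\s$ lands for one parameter in a component of $\C\sm Z_\s$, then it lands throughout this component, and the landing point is holomorphic in $\kappa$. By the identity theorem:
\begin{itemize}
\item[$(*)$] If $g_\s$ lands at a repelling periodic point at the start of a path in $\C\sm Z_\s$, then it lands at the analytic continuation of this point at the end of the path.
\end{itemize}

Suppose that $\kappa_0$ is neither attracting nor parabolic. Let $A_n$ be the component of the open set $\C\sm(B_1\cup\dots\cup B_n)$ which contains $\kappa_0$. A parameter ray avoids all barriers, so it lies in $A_n$ as soon as it meets $A_n$. Theorem~\ref{ThmOsc} and \eqref{EqRay} with $t\to\infty$ then give
\begin{equation}\label{EqAddr}
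|\Im a_j(\kappa_0)-2\pi s_j|\le C_1j^2\quad(j\le n)\qquad\text{if $G_\s$ meets $A_n$.}
\end{equation}

\begin{lemma}\label{LemInvisible}
Suppose that $\kappa_0$ is neither attracting nor parabolic, and that $E_{\kappa_0}$ has a point $\alpha$ of period $p$ at which no periodic ray lands. Then there is an $M$ with the following property. If a domain $V$ with $\kappa_0\in V\subset A_p$ meets the bifurcation locus, then it meets a periodic parameter ray $G_\s$ with $\sup_j|s_j|\le M$.
\end{lemma}

\begin{proof}
Join $\kappa_0$ to a Misiurewicz parameter by a path in $V$ which avoids the countably many parabolic parameters, and continue $\alpha$ along it. At the end of the path, $\alpha$ is repelling, and a periodic ray $g_\rr$ lands at it by Proposition~\ref{PropSlow}. By $(*)$, the path meets $Z_\rr$. As $V$ is open, it meets $G_\s$ for some shift $\s$ of $\rr$.

If two dynamic rays land together at a periodic point, then the first entries of their addresses differ by at most $1$. Otherwise, the curve formed by the two rays would be disjoint from its translate by $2\pi i$, although their ends at $+\infty$ are linked. For the Misiurewicz parameter, $g_{\sigma^{j-1}\s}$ and $g_{\sigma^{j-1+kp}\s}$ land together. Hence $|s_{j+kp}-s_j|\le1$ for all $j,k\ge1$. Finally, \eqref{EqAddr} bounds $s_1,\dots,s_p$ independently of $V$.
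\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmDyn}]
Suppose that $\kappa_0$ is not escaping, and that no periodic ray lands at a repelling point of period $p$. By Proposition~\ref{PropSlow}, the singular orbit is unbounded, so $\kappa_0$ is neither attracting nor parabolic.

Each $A_n$ meets the bifurcation locus. To see this, join $\kappa_0$ to an attracting parameter by a path which avoids parabolic parameters. Up to and including its first point in the bifurcation locus, this path avoids all barriers.

So Lemma~\ref{LemInvisible} applies to $V=A_n$ for every $n\ge p$, and \eqref{EqAddr} gives $|\Im a_j(\kappa_0)|\le2\pi M+C_1j^2$ for all $j$. Since $\kappa_0$ does not escape, Lemma~\ref{LemFast}(b) shows that $\Re a_n(\kappa_0)\le c+3\log n$ for some $c$ and all $n$. This contradicts Proposition~\ref{PropSlow}.
\end{proof}

\section{Landing of Parameter Rays}

On addresses bounded by a fixed $M$, the point $g_\s^\kappa(t)$ depends continuously on $(\kappa,\s,t)$, and it is defined on an open set. Indeed, for large $t$ it is a uniform limit of iterated logarithms, and otherwise it is a finite pull-back of such a limit \cite{SZ1,R2,FS}. It is holomorphic in $\kappa$, so by Hurwitz's theorem $G_\s(t)$ depends continuously on $(\s,t)$.

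\begin{proof}[Proof of Theorem~\ref{ThmPara}]
The parabolic case is contained in \cite{S2}. So let $\kappa_0$ have an irrationally indifferent point $\alpha$ of period $p$. No periodic ray lands at $\alpha$, by the Snail Lemma \cite[Lemma 16.2]{M}. Applying Lemma~\ref{LemInvisible} to small disks around $\kappa_0$, we find periodic addresses $\s^k$, all bounded by $M$, and $t_k>0$ such that $G_k(t_k)\to\kappa_0$, where $G_k:=G_{\s^k}$. We may assume that $\s^k\to\s$. The $t_k$ are bounded, by \eqref{EqRay} and \eqref{EqUpper}. As $\kappa_0$ does not escape, continuity gives $t_k\to0$. We claim that $G_\s$ lands at $\kappa_0$.

Suppose not. Then there is a small closed disk $\Delta$ around $\kappa_0$ such that $G_\s(t)\notin\Delta$ for arbitrarily small $t$. We may assume that $\alpha$ and its multiplier $\mu$ are holomorphic near $\Delta$, and that $\arg\mu$ varies by less than $\pi$ on $\Delta$. After passing to a subsequence, there are $u_k\to0$ with $G_k(u_k)\notin\Delta$. Follow $G_k$ from $t_k$ towards $u_k$ until it first meets $\partial\Delta$, and call this arc $J_k$. We may assume that the $J_k$ converge to a continuum $J\subset\Delta$. It joins $\kappa_0$ to $\partial\Delta$ and contains no attracting parameter.

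{\bf(1)} {\em Proposition~\ref{PropSlow} applies to all parameters in $J$.} By Theorem~\ref{ThmOsc} and \eqref{EqRay}, $|\Im a_j|\le(2\pi M+C_1)j^2$ on all $G_k$. Let $c$ be the corresponding constant from Lemma~\ref{LemFast}(b) for parameters in $\Delta$. Suppose that $\Re a_n>c+3\log n$ at some point of $J$. Then the same holds at points $G_k(v_k)\in J_k$, where $v_k\to0$. The lemma and \eqref{EqRay} give $F^{\circ(n-1)}(v_k)\ge c-1\ge1$, which is impossible.

{\bf(2)} {\em We have $|\mu|=1$ on $J$.} Otherwise $|\mu|>1$ at uncountably many points of $J$, and so at a non-parabolic $\kappa_1\in J$. By (1), a periodic ray $g_\rr$ lands at $\alpha(\kappa_1)$. The set $Z_\rr$ consists of finitely many parameter rays and their parabolic landing points, so it contains neither $\kappa_0$ nor $\kappa_1$. For large $k$, the arc $J_k$ passes close to both of these points. It is therefore not contained in $Z_\rr$, and hence is disjoint from $Z_\rr$. This gives a path from $\kappa_1$ to $\kappa_0$ in $\Delta\sm Z_\rr$. By $(*)$, the ray $g_\rr$ lands at $\alpha(\kappa_0)$, a contradiction.

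{\bf(3)} Since $\mu$ is not constant, $\mu(J)$ is a non-degenerate arc of the unit circle. Choose a root of unity $\omega$ in its interior, say $\omega^q=1$. All cycles are repelling on $J_k$. So for large $k$ there are $\kappa_k\in J_k$ with $\mu(\kappa_k)=r_k\omega$, where $r_k>1$ and $r_k\to1$. We may assume that $\kappa_k\to\kappa_*$.

Take a small circle around $\alpha(\kappa_*)$ which contains no fixed point of $E_{\kappa_*}^{\circ pq}$. The integrals
\[
\frac1{2\pi i}\oint\frac{dz}{z-E_{\kappa_k}^{\circ pq}(z)}
\]
over this circle are bounded, and so is the number of fixed points inside it. Each integral is the sum of the indices $1/(1-\lambda)$, where $\lambda$ runs over the multipliers of these fixed points \cite[Section 12]{M}. As $|\lambda|>1$, every index has real part less than $\frac12$. But the index of $\alpha(\kappa_k)$ is $1/(1-r_k^q)$, which tends to $-\infty$. This contradiction completes the proof.
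\end{proof}

We do not prove the conjecture of Eremenko and Lyubich \cite{EL1} that hyperbolicity is dense in exponential parameter space. Theorem~\ref{ThmQueer} carries out the first half of the approach proposed at the end of \cite{S2}: the conjecture is now equivalent to the statement that every non-hyperbolic component is unbounded. We also do not know whether the order $n^2$ in Theorem~\ref{ThmOsc} is optimal.

\end{document}
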